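\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vp}{\dot\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
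\title{Rigidity of Compact Hermitian Manifolds\\
with Constant Negative Holomorphic Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper, we show that a Hermitian metric on a compact complex
manifold is K\"ahler whenever its Chern connection satisfies
\[
R(v,\bar v,v,\bar v)=c\,|v|^4
\]
for a constant $c<0$. The manifold is then a quotient of the unit ball.
This settles the negative case of the constant holomorphic sectional
curvature conjecture in every dimension. No condition is placed on the
torsion, and the manifold is not assumed to admit a K\"ahler metric.
As an application, a compact Hermitian manifold of dimension at least two
cannot have nonzero constant real bisectional curvature. The proof
differentiates the metric along the radial field of a K\"ahler--Einstein
metric, whose existence we obtain from a variational problem for
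holomorphic discs. Two examples show the role of the hypotheses.
\end{abstract}

\section{Introduction}
A complete K\"ahler manifold of constant negative holomorphic sectional
curvature is covered by the unit ball \cite{KN}. For a Hermitian metric
$g$, the holomorphic sectional curvature
\[
H_g(v)=\frac{R(v,\bar v,v,\bar v)}{|v|^4}
\]
of the Chern connection determines only part of the curvature tensor.
A conjecture going back to the work of Balas \cite{Ba} and
Balas--Gauduchon \cite{BG} asserts that, on a compact manifold, the
condition $H_g\equiv c\ne0$ nevertheless forces $g$ to be K\"ahler.

For surfaces, this was proved in \cite{BG} when $c<0$ and by Apostolov,
Davidov and Mu\v skarov \cite{ADM} in general. The results in higher
dimensions known to us need extra hypotheses. They cover, among others,
Chern K\"ahler-like metrics \cite{Ta}, Bismut K\"ahler-like metrics
\cite{RZ}, and locally conformally K\"ahler metrics with $c<0$
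\cite{CCN}. We prove the conjecture for $c<0$ in full. All manifolds are
connected and all metrics are smooth.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a compact Hermitian manifold of dimension $n$ with
$H_g\equiv c<0$. Then $g$ is K\"ahler. Its universal cover is
biholomorphically isometric to
\[
\Bigl(\B^n,-\frac2c\,g_{\B^n}\Bigr),
\]
where $g_{\B^n}$ is the invariant metric of the ball with $H\equiv-2$.
\end{theorem}

The case $c>0$ is not settled here; see Remark~\ref{rem:positive}.

As an application, consider the real bisectional curvature of Yang and
Zheng \cite{YZ}. It is the quantity
\begin{equation}\label{eq:rbc}
|a|^{-2}\sum_{j,k}R_{j\bar jk\bar k}\,a_ja_k,
\end{equation}
regarded as a function of a unitary frame and of a nonzero
$a\in[0,\infty)^n$. They proved that, if it is constant on a compact
manifold of dimension at least two, then the constant is nonpositive. They
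conjectured in particular that it must be zero.

\begin{theorem}\label{thm:rbc}
If a compact Hermitian manifold of dimension $n\ge2$ has constant real
bisectional curvature $c$, then $c=0$.
\end{theorem}

Theorem~\ref{thm:main} is the equality case of the following comparison.

\begin{theorem}\label{thm:compare}
Let $(M,g)$ be a compact Hermitian manifold of dimension $n$ with
$H_g\le-2$. Then $M$ carries a K\"ahler metric $g_0$ with
$\operatorname{Ric}(g_0)=-(n+1)g_0$, and
\begin{equation}\label{eq:compare}
\int_M\tr_{g_0}g\,\dd V_{g_0}\le n\int_M\dd V_{g_0}.
\end{equation}
Moreover, each of the following statements implies the other two:
\begin{enumerate}
\item[(i)] $H_g\equiv-2$;
\item[(ii)] $g=g_0$;
\item[(iii)] equality holds in \eqref{eq:compare}.
\end{enumerate}
\end{theorem}

The rigidity argument resembles a computation of J.~Li, L.~Li and C.~Qiu
\cite{LLQ} from complex Finsler geometry. They consider two tensors $A,B$
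whose product vanishes by the K\"ahler--Finsler condition. Along the
conjugate radial field $\bar\chi$, the derivative of $A$ is $\overline B$,
and the derivative of $B$ is a curvature term. Applying $\bar\chi$ to $AB$
therefore equates a Hermitian square with a multiple of the curvature
constant. We use the radial field of $g_0$. In place of $A$ we take the
fiber differential of $g(v,\bar v)$, and in place of $B$ the difference of
the sprays of $g$ and $g_0$. Their product no longer vanishes, but its
radial derivative has integral zero because $g_0$ is K\"ahler. A weighted
scalar curvature identity gives the opposite inequality.

The larger part of the work is to produce $g_0$. When $g$ is K\"ahler, this
is the theorem of Wu--Yau \cite{WY} and Tosatti--Yang \cite{TY}. The
Hermitian versions in \cite{YZ,LS} assume a sign on the real bisectional
curvature, together with the existence of a K\"ahler or pluriclosed metric.
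A recent preprint of OpenAI \cite{OAI} proves that a compact hyperbolic
\emph{K\"ahler} manifold has ample canonical bundle. None of these applies
to an arbitrary compact Hermitian manifold.

We maximize a functional on holomorphic discs and vary the maximizer along
a holomorphic frame that is unitary on the boundary. Second variation
along holomorphic sections goes back to Siu--Yau \cite{SY}. We understand
that extremal discs also underlie \cite{OAI}, and we claim no novelty for
that general strategy. The point here is that every term of our functional
is an integral over a circle, so torsion produces no interior error terms.
We also recall an announcement, for which we cannot give a reference, of
Theorem~\ref{thm:main} for manifolds assumed to be in Fujiki's class
$\mathcal C$. Accordingly, we claim no priority for the special case
treated in Section~3.

Section~2 fixes the notation and states the results that we quote.
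Section~3 proves rigidity when $g_0$ is given. Section~4 contains the
variational argument. In Section~5 we construct $g_0$ and prove the three
theorems. Section~6 gives two examples.

\section{Preliminaries and conventions}
\subsection{The Chern connection and the radial field}
Let $(M,g)$ be a compact Hermitian manifold of dimension $n$, and let
$(z,v)$ be induced holomorphic coordinates on $TM=T^{1,0}M$. Repeated
indices are summed. Put
\[
\partial_j=\frac{\partial}{\partial z^j},\qquad
\vp_j=\frac{\partial}{\partial v^j},\qquad
G=g_{j\bar k}v^j\bar v^k,\qquad G_i=\vp_iG=g_{i\bar k}\bar v^k.
\]
The connection coefficients, torsion, torsion form and curvature are
\[
\Gamma^i_{jk}=g^{\bar ai}\partial_jg_{k\bar a},\quad
T^i_{jk}=\Gamma^i_{jk}-\Gamma^i_{kj},\quad
\eta_j=T^k_{jk},\quad
R_{j\bar\ell k}{}^i=-\partial_{\bar\ell}\Gamma^i_{jk},
\]
and $R_{j\bar\ell k\bar m}=g_{i\bar m}R_{j\bar\ell k}{}^i$. As in
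\cite{AP,LLQ}, the spray, the radial field and the radial curvature are
\begin{equation}\label{eq:spray}
S^i=\Gamma^i_{jk}v^jv^k,\qquad
\chi=v^j\partial_j-S^i\vp_i,\qquad
R^i=-\bar v^\ell\partial_{\bar\ell}S^i.
\end{equation}
Thus $G_iR^i=H_gG^2$. (The holomorphic sectional curvature of \cite{LLQ}
is $2H_g$.)

For any Hermitian metric $h$, we write
\[
\omega_h=\sqrt{-1}\,h_{j\bar k}\,\dd z^j\wedge\dd\bar z^k,\qquad
\dd V_h=\omega_h^n,\qquad \Theta_h=\ddb\log\det h.
\]
The form $\Theta_h$ is the curvature of the induced metric on the canonical
bundle $K_M$. It is the negative of the first Chern--Ricci form.

The mean value of $v^jv^k\bar v^\ell\bar v^m$ over the unit sphere of
$\C^n$ is
\begin{equation}\label{eq:moment}
\frac{\delta_{j\ell}\delta_{km}+\delta_{jm}\delta_{k\ell}}{n(n+1)}.
\end{equation}
Hence the mean value of $H_g$ at a point is $(s+\hat s)/(n(n+1))$, where
\[
s=g^{\bar\ell j}R_{j\bar\ell k}{}^k,\qquad
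\hat s=g^{\bar\ell j}R_{k\bar\ell j}{}^k.
\]
For a $(1,0)$-form $\alpha$, set
$\delta\alpha=g^{\bar\ell j}\partial_{\bar\ell}\alpha_j$. The next lemma
is standard.

\begin{lemma}\label{lem:div}
We have $s-\hat s=-\delta\eta$. For every smooth $(1,0)$-form $\alpha$,
\[
\int_M\delta\alpha\,\dd V_g=-\int_M\langle\alpha,\eta\rangle_g\,\dd V_g.
\]
\end{lemma}
\begin{proof}
The first identity follows from the definitions. Next,
\[
\partial_{\bar\ell}g^{\bar\ell j}=-g^{\bar aj}\overline{\Gamma^k_{ka}},
\qquad
\partial_{\bar a}\log\det g=\overline{\Gamma^k_{ak}}.
\]
So the vector field $g^{\bar\ell j}\alpha_j\partial_{\bar\ell}$ has
divergence $\delta\alpha+\langle\alpha,\eta\rangle_g$ with respect to
$\dd V_g$.
\end{proof}

Let $\D$ be the unit disc, $\T$ its boundary, and $m$ the rotation
invariant probability measure on $\T$. If $f:\D\to M$ is holomorphic and
$\sigma$ is a holomorphic section of $f^*TM$, then
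\begin{align}
\partial_\zeta\partial_{\bar\zeta}|\sigma|^2
&=|\nabla_\zeta\sigma|^2-R(f',\bar f',\sigma,\bar\sigma),
\label{eq:bochner}\\
\partial_\zeta\partial_{\bar\zeta}\log|\sigma|^2
&\ge-|\sigma|^{-2}R(f',\bar f',\sigma,\bar\sigma)
\qquad\text{where }\sigma\ne0.\label{eq:logbochner}
\end{align}
The same formulas hold for any Hermitian holomorphic bundle, with its own
curvature. If $H_g\le-2$, then \eqref{eq:logbochner} with $\sigma=f'$ gives
$\partial_\zeta\partial_{\bar\zeta}\log|f'|_g^2\ge2|f'|_g^2$. Together with
the Ahlfors--Schwarz lemma, this shows that
\begin{equation}\label{eq:schwarz}
|f'|_g\text{ and }|f'|_g^2\text{ are subharmonic},\qquad
|f'(\zeta)|_g\le\frac1{1-|\zeta|^2}.
\end{equation}
In particular, $M$ then contains no rational curve.

\subsection{Known results on discs and line bundles}
We quote the following results. None of them assumes that the manifold is
K\"ahler.

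\begin{proposition}\label{prop:discs}
Let $X$ be a complex manifold of dimension $d$.
\begin{enumerate}
\item[(a)] \textup{(Forstneri\v c \cite[Theorem 1.2]{Fo}.)} Let
$f:\Db\to X$ be continuous and holomorphic in $\D$. Some open neighborhood
of its graph in $\C\times X$ is biholomorphic to an open subset of
$\C\times\C^d$, by a map that preserves the first coordinate.
\item[(b)] \textup{(Wiener--Masani factorization; see
\cite[Theorem 8.1.1]{PS}.)} Let $Q$ be a smooth positive definite
Hermitian matrix function on $\T$. There is a smooth invertible matrix
function $a$ on $\Db$, holomorphic in $\D$, with $a^*Qa=I$ on $\T$.
\item[(c)] \textup{(Poletsky, Rosay \cite{Ro}.)} For a continuous function
$u$ on $X$, let $\widehat u(x)$ be the infimum of $\int_\T u\circ F\,\dd m$
over all maps $F$ into $X$ that are holomorphic near $\Db$ and satisfy
$F(0)=x$. Then $\widehat u$ is plurisubharmonic or identically $-\infty$.
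\end{enumerate}
\end{proposition}

In \cite{Fo}, the model in (a) is a holomorphic vector bundle over a
neighborhood of $\Db$. It is trivial over a slightly larger disc.

\begin{proposition}\label{prop:bundles}
Let $(M,g)$ be a compact Hermitian manifold of dimension $n$.
\begin{enumerate}
\item[(a)] \textup{(Demailly \cite{De92}.)} Suppose that
$\Theta_g+\ddb V\ge0$ for a bounded quasi-plurisubharmonic function $V$.
Then, for every $t>0$, there is a smooth function $u_t$ with
$t\omega_g+\Theta_g+\ddb u_t>0$.
\item[(b)] \textup{(Cherrier \cite{Ch}.)} For every Hermitian form
$\alpha$ and every smooth real function $F$, there is a smooth $\varphi$
with $\alpha+\ddb\varphi>0$ and
$(\alpha+\ddb\varphi)^n=e^{\varphi+F}\alpha^n$.
\item[(c)] \textup{(Demailly \cite{De85}.)} Let $\Theta$ be the curvature
form of a smooth metric on a holomorphic line bundle $L$. Let $M(\le1)$ be
the set where $\Theta$ is nondegenerate with at most one negative
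eigenvalue. If $\int_{M(\le1)}\Theta^n>0$, then $L$ is big and $M$ is
Moishezon.
\item[(d)] \textup{(\cite{Ca,VP}.)} If $M$ is Moishezon and contains no
rational curve, then $M$ is projective.
\item[(e)] \textup{(Kawamata; see \cite[Lemma 2.1]{DT}.)} If $M$ is
projective, contains no rational curve, and $K_M$ is big, then $K_M$ is
ample.
\item[(f)] \textup{(Aubin \cite{Au}, Yau \cite{Yau}.)} If $K_M$ is ample,
there is a K\"ahler metric $g_0$ with $\Theta_{g_0}=(n+1)\omega_{g_0}$.
\end{enumerate}
\end{proposition}

\section{Rigidity on K\"ahler--Einstein manifolds}
In this section, $g_0$ is a K\"ahler metric on $M$ with
$\Theta_{g_0}=(n+1)\omega_{g_0}$. Objects attached to $g_0$ carry the index
$0$. Put
\[
\mu=\frac1n\tr_{g_0}g,\qquad
\psi=\log\frac{\det g}{\det g_0},\qquad \nu=e^{\psi/n}.
\]
The inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:amgm}
\mu\ge\nu,\qquad \frac1n\tr_gg_0\ge\nu^{-1}.
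\end{equation}

\begin{theorem}\label{thm:KE}
If $H_g\le-2$, then $\int_M(\mu-1)\,\dd V_0\le0$, with equality only for
$g=g_0$. If $H_g\equiv-2$, then $g=g_0$.
\end{theorem}

\subsection{Two integral inequalities}
Let $D^i=S^i-S_0^i$. The next lemma is the counterpart of identities
(3.13), (3.15) and (3.18) of \cite{LLQ}.

\begin{lemma}\label{lem:radial}
We have
\begin{equation}\label{eq:pair}
\chi_0G=G_iD^i,\qquad
\bar\chi_0G_i=g_{i\bar k}\overline{D^k},\qquad
\bar\chi_0D^i=R_0^i-R^i.
\end{equation}
Consequently,
\begin{equation}\label{eq:radial}
\bar\chi_0\chi_0G=|D|_g^2-H_gG^2+G_iR_0^i.
\end{equation}
\end{lemma}
\begin{proof}
By the definition of $\Gamma$,
\[
v^j\partial_jG=G_iS^i,\qquad
\bar v^\ell\partial_{\bar\ell}G_i=g_{i\bar k}\overline{S^k}.
\]
These give the first two identities. Since $D$ is holomorphic in $v$, we
have $\bar\chi_0D^i=\bar v^\ell\partial_{\bar\ell}D^i$, and the third
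follows from \eqref{eq:spray}. Now apply $\bar\chi_0$ to the product
$G_iD^i$.
\end{proof}

Let $\Av$ denote the mean value over the $g_0$-unit sphere of each tangent
space. Thus $\Av G=\mu$.

\begin{lemma}\label{lem:first}
If $H_g\le-2$, then
\begin{equation}\label{eq:first}
\int_M\Bigl(\Av\bigl[(G-1)^2\bigr]+\mu-1\Bigr)\dd V_0\le0.
\end{equation}
\end{lemma}
\begin{proof}
The left side of \eqref{eq:radial} equals
$(\nabla^0_{\bar\ell}\nabla^0_jg_{k\bar m})v^jv^k\bar v^\ell\bar v^m$.
In a $g_0$-unitary frame, \eqref{eq:moment} gives
\[
n(n+1)\Av(\bar\chi_0\chi_0G)
=\nabla^0_{\bar j}\nabla^0_jg_{k\bar k}
+\nabla^0_{\bar k}\nabla^0_jg_{k\bar j}.
\]
This is a divergence for the K\"ahler metric $g_0$, so it has integral
zero. The K\"ahler symmetries and the Einstein equation give
\[
n(n+1)\Av(G_iR_0^i)
=g_{i\bar k}(R_0)_{j\bar jk}{}^i+g_{i\bar j}(R_0)_{j\bar kk}{}^i
=-2(n+1)\tr_{g_0}g.
\]
That is, $\Av(G_iR_0^i)=-2\mu$. Integrating \eqref{eq:radial} and using
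$H_g\le-2$, we obtain $\int_M(\Av[G^2]-\mu)\,\dd V_0\le0$. The integrand
is the one in \eqref{eq:first}.
\end{proof}

\begin{lemma}\label{lem:second}
If $H_g\equiv-2$, then
\begin{equation}\label{eq:second}
\int_M(1-\nu)\,\nu^{-n-1}\,\dd V_0\le0.
\end{equation}
\end{lemma}
\begin{proof}
We have $s+\hat s=-2n(n+1)$, so Lemma~\ref{lem:div} gives
$2s=-2n(n+1)-\delta\eta$. On the other hand,
\[
s=-g^{\bar\ell j}\partial_j\partial_{\bar\ell}\log\det g
=-\delta(\partial\psi)-(n+1)\tr_gg_0.
\]
With $\alpha=\eta-2\partial\psi$, it follows that
\[
2(n+1)(\tr_gg_0-n)=\delta\alpha.
\]
Applying Lemma~\ref{lem:div} to $e^{-2\psi}\alpha$, we find
\[
\int_Me^{-2\psi}\delta\alpha\,\dd V_g
=-\int_Me^{-2\psi}\langle\alpha,\eta-2\partial\psi\rangle_g\,\dd V_g
=-\int_Me^{-2\psi}|\alpha|_g^2\,\dd V_g\le0.
\]
Since $e^{-2\psi}\dd V_g=\nu^{-n}\dd V_0$, the second inequality in
\eqref{eq:amgm} yields \eqref{eq:second}.
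\end{proof}

\subsection{Proof of Theorem 3.1}
\begin{proof}[Proof of Theorem~\ref{thm:KE}]
The first assertion follows from \eqref{eq:first}, because $G\equiv1$ on
the $g_0$-unit sphere bundle means $g=g_0$. Now let $H_g\equiv-2$. Add
\eqref{eq:first} and \eqref{eq:second}, and use $\mu\ge\nu$. This gives
\[
\int_M\Bigl(\Av\bigl[(G-1)^2\bigr]
+(\nu-1)\bigl(1-\nu^{-n-1}\bigr)\Bigr)\dd V_0\le0.
\]
Both terms of the integrand are nonnegative. Hence both vanish, and
$g=g_0$.
\end{proof}

\begin{remark}\label{rem:positive}
For either sign of $c\ne0$, the radial condition $R^i=cGv^i$ of \cite{LLQ}
forces a Hermitian metric to be K\"ahler. Indeed, it says that
$-\partial_{\bar\ell}S^i=c\,g_{j\bar\ell}v^jv^i$, so
$\partial_{\bar k}g_{j\bar\ell}$ is symmetric in $k,\ell$. The conjecture
thus asks whether the scalar identity $G_iR^i=cG^2$ implies this vector
identity on a compact manifold. For $c>0$, the terms $|D|_g^2$ and
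$-H_gG^2$ in \eqref{eq:radial} have opposite signs, and our argument does
not apply.
\end{remark}

\section{An inequality for holomorphic discs}
In this section we assume only that $(M,g)$ is compact and $H_g\le-2$.
For a holomorphic map $f:\D\to M$, put
\[
E(f)=\sup_{0<r<1}\int_\T|f'(r\zeta)|_g^2\,\dd m(\zeta),
\]
and let $\cD$ be the set of such maps with $E(f)<\infty$. By
\eqref{eq:schwarz}, the integral is nondecreasing in $r$. For a Hermitian
metric $h$ on $M$ and $f\in\cD$, define
\[
I_h(f)=\log\frac{\det h}{\det g}\bigl(f(0)\bigr)
+\frac1\pi\int_\D\log\frac1{|\zeta|}\,f^*\Theta_h.
\]
The integral converges absolutely, since $f$ has finite area.

\begin{theorem}\label{thm:disc}
There is a constant $C_0$, depending only on $(M,g)$, such that
\[
I_h(f)\ge-C_0
\]
for all $f\in\cD$ and all Hermitian metrics $h$ with
$\Theta_h\le\omega_h$.
\end{theorem}

Fix such an $h$. The symbol $C_h$ denotes positive constants that may
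depend on $M$, $g$ and $h$, but not on the disc.

\subsection{Compactness and second variation}
\begin{lemma}\label{lem:compact}
Every $f\in\cD$ extends continuously to $\Db$. For the topology of uniform
convergence on $\Db$, the function $E$ is lower semicontinuous, and each
set $\{E\le A\}$ is compact.
\end{lemma}
\begin{proof}
The Poisson estimate for the subharmonic function $|f'|_g^2$ gives
\[
|f'(\zeta)|_g^2\le\frac{2E(f)}{1-|\zeta|}.
\]
Join two points at a small distance $d$ by moving radially inward a
distance $d$, then across, then outward. Integrating the estimate along
this path shows that $f$ is H\"older continuous of exponent $1/2$, with
constant controlled by $E(f)$. Uniform convergence of holomorphic maps
implies $C^1$ convergence on compact subsets of $\D$. So $E$ is a supremum
of continuous functions. Compactness now follows from the
Arzel\`a--Ascoli theorem.
\end{proof}

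Let $\cW$ be the space of holomorphic maps $y:\D\to\C^n$ whose derivative
lies in the Hardy space $H^2$. By the same argument, its elements are
H\"older continuous on $\Db$, with constant controlled by $\|y'\|_{H^2}$.

Fix $f\in\cD$. Proposition~\ref{prop:discs}(a) provides an open set
$U\subset\C\times\C^n$ and a holomorphic map $\Lambda:U\to M$ such that the
fields $e_i=\partial\Lambda/\partial x^i$ form a frame of $\Lambda^*TM$ and
\[
f(\zeta)=\Lambda\bigl(\zeta,x(\zeta)\bigr)\qquad(\zeta\in\Db).
\]
Here $x$ is continuous on $\Db$ and holomorphic in $\D$, with graph in $U$.
Every disc uniformly close to $f$ has such a representation, by a map
uniformly close to $x$. Since $f'=\partial_\zeta\Lambda+(x^i)'e_i$,
finiteness of $E$ is equivalent to $x\in\cW$. In that case $f'$ has $L^2$
boundary values, and
\begin{equation}\label{eq:Eboundary}
E(f)=\int_\T|f'|_g^2\,\dd m.
\end{equation}
The smooth function $P=\log\det\bigl(h(e_i,\bar e_j)\bigr)$ on $U$
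satisfies $\ddb P=\Lambda^*\Theta_h$. Jensen's formula on circles of radius
$r\to1$ gives
\begin{equation}\label{eq:Iboundary}
I_h(f)=\log\frac{\det h}{\det g}\bigl(f(0)\bigr)
+\int_\T P\bigl(\zeta,x(\zeta)\bigr)\dd m-P\bigl(0,x(0)\bigr).
\end{equation}
This formula also holds for nearby discs. Hence $I_h$ is continuous on
$\cD$.

Call a field $\sigma=y^i(\zeta)\,e_i(\zeta,x(\zeta))$ along $f$
\emph{admissible} if $y\in\cW$. In the frame $(e_i)$, its covariant
derivative for the Chern connection of $h$ is
\begin{equation}\label{eq:covariant}
\nabla^h_\zeta\sigma=y'+ay,\qquad
a(\zeta)=a_0(\zeta,x)+a_j(\zeta,x)\,(x^j)',
\end{equation}
where $a_0,\dots,a_n$ are smooth matrix functions on $U$. It therefore has
$L^2$ boundary values.

\begin{lemma}\label{lem:variation}
Let $\sigma$ be admissible with $\sigma(0)=0$. For small $\lambda\in\C$,
put
\[
f_\lambda(\zeta)=\Lambda\bigl(\zeta,x(\zeta)+\lambda y(\zeta)\bigr).
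\]
Then $f_\lambda\in\cD$ and $f_\lambda(0)=f(0)$. The functions
$I_h(f_\lambda)$ and $E(f_\lambda)$ are smooth in $\lambda$. At
$\lambda=0$, the derivative $\partial_\lambda I_h(f_\lambda)$ is complex
linear in $\sigma$, and
\begin{align}
\partial_\lambda\partial_{\bar\lambda}I_h(f_\lambda)
&\le\int_\T|\sigma|_h^2\,\dd m,\label{eq:varI}\\
\partial_\lambda\partial_{\bar\lambda}E(f_\lambda)
&\le C_h\int_\T\bigl(|\nabla^h_\zeta\sigma|_h^2
+|\sigma|_h^2|f'|_g^2\bigr)\dd m.\label{eq:varE}
\end{align}
\end{lemma}
\begin{proof}
The maps $x,y$ are bounded and $x',y'$ lie in $L^2(\T)$. We may therefore
differentiate \eqref{eq:Eboundary} and \eqref{eq:Iboundary} under the
integral sign. At $\lambda=0$,
\[
\partial_\lambda I_h=\int_\T P_{x^i}y^i\,\dd m,\qquad
\partial_\lambda\partial_{\bar\lambda}I_h
=\int_\T P_{x^i\bar x^j}y^i\bar y^j\,\dd m.
\]
The last integrand is the Hermitian form of $\Theta_h$ evaluated on
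$\sigma$. Since $\Theta_h\le\omega_h$, this proves \eqref{eq:varI}.

For fixed $\zeta$, the vector $f_\lambda'(\zeta)$ is a holomorphic field
along the curve $\lambda\mapsto f_\lambda(\zeta)$. By \eqref{eq:bochner},
at $\lambda=0$,
\[
\partial_\lambda\partial_{\bar\lambda}|f_\lambda'|_g^2
=|\nabla^g_\zeta\sigma+T(\sigma,f')|_g^2
-R(\sigma,\bar\sigma,f',\bar f').
\]
Both sides are continuous functions of $(\zeta,x,y,x',y')$, so the identity
also holds almost everywhere on $\T$. The tensors $T$, $R$ and
$\nabla^g-\nabla^h$ are bounded on $M$. This gives \eqref{eq:varE}.
\end{proof}

\subsection{A holomorphic field with controlled boundary derivative}
The essential point in the next lemma is that the last bound is linear in
$E(f)$.

\begin{lemma}\label{lem:field}
Along every $f\in\cD$ there is an admissible field $\sigma$ such that
\begin{equation}\label{eq:field}
|\sigma|_h=1\ \text{on }\T,\qquad
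|\sigma(0)|_g^2\ge e^{-I_h(f)/n},\qquad
\int_\T|\nabla^h_\zeta\sigma|_h^2\,\dd m\le C_hE(f).
\end{equation}
\end{lemma}
\begin{proof}
In Steps 1--3, we assume that $f$ is holomorphic near $\Db$.

\emph{Step 1: choice of the field.}
By Proposition~\ref{prop:discs}(b), the bundle $f^*TM$ has a holomorphic
frame $\sigma_1,\dots,\sigma_n$, smooth on $\Db$, whose Gram matrix
$Q=(h(\sigma_i,\bar\sigma_j))$ is the identity on $\T$. We have
$\ddb\log\det Q=f^*\Theta_h$. Jensen's formula therefore gives
\[
\det\bigl(g(\sigma_i,\bar\sigma_j)\bigr)(0)
=\frac{\det g}{\det h}\bigl(f(0)\bigr)\det Q(0)=e^{-I_h(f)}.
\]
The largest eigenvalue of this $g$-Gram matrix is at least
$e^{-I_h(f)/n}$. So, for a suitable constant unit vector $\xi\in\C^n$, the
field $\sigma=\xi^i\sigma_i$ has the first two properties in
\eqref{eq:field}.

\emph{Step 2: a barrier for the Gram matrix.}
Let $w$ solve
\[
\partial_\zeta\partial_{\bar\zeta}w=-|f'|_g^2\ \text{in }\D,\qquad
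w=0\ \text{on }\T,
\]
and put $b=-\partial_rw\ge0$ on $\T$. Choose $K$ such that
$|R^h(v,\bar v,e,\bar e)|\le K|v|_g^2|e|_h^2$ on $M$. For every constant
unit vector $\xi$, the function $\log|\xi^i\sigma_i|_h^2-Kw$ is subharmonic
by \eqref{eq:logbochner}, and it vanishes on $\T$. Thus $Q\le e^{Kw}I$.
The same argument applies to the dual frame. Hence
\[
e^{-Kw}I\le Q\le e^{Kw}I\quad\text{on }\Db,
\]
with equality on $\T$. It follows that $\partial_rQ$ has operator norm at
most $Kb$ on $\T$. The tangential derivative of $Q$ vanishes there. Since
$\partial_\zeta Q_{ij}=h(\nabla^h_\zeta\sigma_i,\bar\sigma_j)$ and the
frame is unitary on $\T$, we obtain
\begin{equation}\label{eq:barrier}
|\nabla^h_\zeta\sigma|_h\le\tfrac12Kb\quad\text{on }\T.
\end{equation}

\emph{Step 3: the $L^2$ norm of $b$.}
For a function $\phi\ge0$ on $\T$, let $\widetilde\phi$ be its harmonic
extension and let $\phi^*(\zeta)=\sup_{r<1}\widetilde\phi(r\zeta)$. By the
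Hardy--Littlewood maximal theorem, $\|\phi^*\|_2\le C_1\|\phi\|_2$ in
$L^2(m)$, with an absolute constant $C_1$. Let $N$ be this maximal function
for the restriction of $|f'|_g$ to $\T$. Both parts of \eqref{eq:schwarz}
together give
\[
|f'(r\zeta)|_g\le\min\Bigl\{N(\zeta),\frac1{1-r}\Bigr\}
\qquad(\zeta\in\T).
\]
Therefore
\[
\int_0^1|f'(r\zeta)|_g^2\,\dd r
\le\int_0^\infty\min\{N(\zeta),t^{-1}\}^2\,\dd t=2N(\zeta).
\]
Apply Green's formula to $w$ and $\widetilde b$, using
$\Delta w=-4|f'|_g^2$:
\[
\|b\|_2^2
=4\int_\T\int_0^1\widetilde b(r\zeta)\,|f'(r\zeta)|_g^2\,r\,\dd r\,\dd m
\le8\int_\T b^*N\,\dd m
\le8C_1^2\,\|b\|_2\,E(f)^{1/2}.
\]
So $\|b\|_2^2\le64C_1^4E(f)$. With \eqref{eq:barrier}, this proves the last
bound in \eqref{eq:field}.

\emph{Step 4: general discs.}
Let $f\in\cD$, and put $f^r(\zeta)=f(r\zeta)$ for $r<1$. Then
$E(f^r)\le E(f)$. As $r\to1$, we have $f^r\to f$ uniformly, and hence
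$I_h(f^r)\to I_h(f)$. Write the field constructed along $f^r$ as
\[
\sigma^r(\zeta)=y_r^i(\zeta)\,e_i\bigl(r\zeta,x(r\zeta)\bigr).
\]
In this frame its covariant derivative is $y_r'+ra(r\zeta)y_r$, with $a$
as in \eqref{eq:covariant}, and $ra(r\zeta)\to a(\zeta)$ in $L^2(\T)$.

The first property in \eqref{eq:field} bounds $y_r$ uniformly on $\T$, and
hence on $\Db$. The third then bounds $y_r'$ in $H^2$. Along a sequence
$r\to1$, we thus have $y_r\to y$ uniformly and $y_r'\to y'$ weakly in
$H^2$, for some $y\in\cW$. The first two properties pass to the limit.
Moreover, $y_r'+ra(r\zeta)y_r\to y'+ay$ weakly in $L^2(\T)$, and the Gram
matrices of the frames converge uniformly. By weak lower semicontinuity,
the third property passes to the limit with the same constant.
\end{proof}

\subsection{Proof of Theorem 4.1}
\begin{proof}[Proof of Theorem~\ref{thm:disc}]
By compactness, there is $\kappa\in(0,1)$ such that every $p\in M$ is the
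center of a holomorphic chart $z:U_p\to\B^n$ with
\[
\kappa g\le|\dd z|^2\le\kappa^{-1}g.
\]
By \eqref{eq:schwarz}, there is $r_0\in(0,1)$, depending only on $\kappa$,
such that every holomorphic disc with $f(0)=p$ maps $\{|\zeta|\le r_0\}$
into $\{|z|\le1/2\}$. Define $L$ by
\[
\tfrac12\kappa r_0^4\,e^{L/n}=2,
\]
and put $C_0=L+3$. These numbers do not depend on $h$.

Suppose that $I_h(f_*)<-C_0$ for some $f_*\in\cD$. Let $p=f_*(0)$ and
$\cD_p=\{f\in\cD:f(0)=p\}$. On $\cD_p$ define the continuous function
\[
J(f)=\int_\T\bigl|z\bigl(f(r_0\zeta)\bigr)\bigr|^2\dd m(\zeta)\in[0,1].
\]
Choose a smooth function $\tau:\R\to[0,2]$ with
\[
\tau=0\ \text{on }(-\infty,-L-3],\qquad
\tau=2\ \text{on }[-L,\infty),\qquad 0\le\tau'\le1.
\]
For $\varepsilon>0$, set
\[
\Phi(f)=J(f)-\tau\bigl(I_h(f)\bigr)-\varepsilon\log\bigl(1+E(f)\bigr).
\]
The function $\Phi$ is upper semicontinuous, and $E$ is bounded on each of
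its superlevel sets. By Lemma~\ref{lem:compact}, it attains its maximum at
some $f\in\cD_p$. For small $\varepsilon$, we have
$\Phi(f)\ge\Phi(f_*)>-1$. Then $\tau(I_h(f))<2$, so
\begin{equation}\label{eq:low}
I_h(f)<-L.
\end{equation}

Let $\sigma$ be the field along $f$ given by Lemma~\ref{lem:field}.
Consider the admissible fields $q\sigma$, where
\[
q(\zeta)=\zeta(\alpha+\beta\zeta),\qquad|\alpha|^2+|\beta|^2=1,
\]
and the corresponding variations $f_\lambda\in\cD_p$ of
Lemma~\ref{lem:variation}. All derivatives below are taken at $\lambda=0$.
Since $\partial_\lambda I_h(f_\lambda)$ is complex linear in
$(\alpha,\beta)$, we can choose $(\alpha,\beta)$ so that it vanishes. We
estimate the three terms of $\Phi$ for this choice.

First, the term containing $\tau''$ drops out. By \eqref{eq:varI} and
$\int_\T|q|^2\dd m=1$,
\begin{equation}\label{eq:term1}
\partial_\lambda\partial_{\bar\lambda}\,\tau\bigl(I_h(f_\lambda)\bigr)
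=\tau'\,\partial_\lambda\partial_{\bar\lambda}I_h(f_\lambda)\le1.
\end{equation}

Second, $|q|\le2$ and $|q'|\le3$ on $\T$. By \eqref{eq:varE} and
\eqref{eq:field},
\begin{equation}\label{eq:term2}
\partial_\lambda\partial_{\bar\lambda}\log\bigl(1+E(f_\lambda)\bigr)
\le\frac{\partial_\lambda\partial_{\bar\lambda}E(f_\lambda)}{1+E(f)}
\le C_h.
\end{equation}
This constant is independent of $f$, and hence of $\varepsilon$.

Third, $z(f_\lambda(r_0\zeta))$ is holomorphic in $\lambda$. We use
convexity of the exponential, Jensen's formula for $q$, and subharmonicity
of $\log|\dd z(\sigma)|^2$:
\begin{align*}
\partial_\lambda\partial_{\bar\lambda}J(f_\lambda)
&=\int_\T\bigl|q\,\dd z(\sigma)\bigr|^2(r_0\zeta)\,\dd m
\ge\exp\int_\T\log\bigl|q\,\dd z(\sigma)\bigr|^2(r_0\zeta)\,\dd m\\
&\ge r_0^2\max\{|\alpha|^2,r_0^2|\beta|^2\}\,
\bigl|\dd z(\sigma(0))\bigr|^2
\ge\tfrac12\kappa r_0^4\,e^{-I_h(f)/n}.
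\end{align*}
By \eqref{eq:low}, the last quantity exceeds $2$.

Since $f$ maximizes $\Phi$, this estimate together with \eqref{eq:term1}
and \eqref{eq:term2} gives
\[
0\ge\partial_\lambda\partial_{\bar\lambda}\Phi(f_\lambda)
\ge2-1-\varepsilon C_h.
\]
This is false for small $\varepsilon$.
\end{proof}

\section{Proofs of Theorems 1.1--1.3}
We first deduce the positivity of $K_M$ from Theorem~\ref{thm:disc}. In
the next two lemmas, $H_g\le-2$, and $A>0$ is a constant with
$\Theta_g\le A\omega_g$.

\begin{lemma}\label{lem:nef}
For every $t>0$, there is a smooth function $u_t$ such that
$t\omega_g+\Theta_g+\ddb u_t>0$.
\end{lemma}
\begin{proof}
Let $X$ be the total space of $\bigwedge^nTM$ with its zero section
removed, and let $u(\xi)=\log|\xi|_g^2$ on $X$. Let $F$ be a disc in $X$,
holomorphic near $\Db$, with projection $f$ to $M$. Then
$\ddb(u\circ F)=f^*\Theta_g$. The metric $h=Ag$ satisfies
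$\Theta_h=\Theta_g\le\omega_h$. By Jensen's formula and
Theorem~\ref{thm:disc},
\[
\int_\T u\circ F\,\dd m-u\bigl(F(0)\bigr)
=I_h(f)-n\log A\ge-C_0-n\log A.
\]
So the envelope $\widehat u$ of Proposition~\ref{prop:discs}(c) is
plurisubharmonic, and
\[
-C_0-n\log A\le\widehat u-u\le0.
\]
Multiplication of the fibers by $\lambda\in\C^*$ adds $\log|\lambda|^2$ to
both $u$ and $\widehat u$. Thus $\widehat u-u$ is the pullback of a bounded
function $V$ on $M$. Restricting $\widehat u$ to the local section
$\partial_1\wedge\dots\wedge\partial_n$, we see that $\log\det g+V$ is
plurisubharmonic. Hence $\Theta_g+\ddb V\ge0$, and
Proposition~\ref{prop:bundles}(a) applies.
\end{proof}

\begin{lemma}\label{lem:ample}
The bundle $K_M$ is ample.
\end{lemma}
\begin{proof}
We use the Monge--Amp\`ere equation of Wu--Yau \cite{WY}. Let $0<t\le1$.
By Lemma~\ref{lem:nef} and Proposition~\ref{prop:bundles}(b), there is a
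smooth function $\varphi_t$ with
\[
\omega_t:=t\omega_g+\Theta_g+\ddb\varphi_t>0,\qquad
\omega_t^n=e^{\varphi_t}\omega_g^n.
\]
Let $h_t$ be the Hermitian metric with form $\omega_t$. Then
\[
\Theta_{h_t}=\Theta_g+\ddb\varphi_t=\omega_t-t\omega_g\le\omega_t.
\]
Theorem~\ref{thm:disc}, applied to $h_t$ and to constant discs, bounds
$\varphi_t$ from below. At a maximum point of $\varphi_t$, we have
$\omega_t\le(1+A)\omega_g$. Thus
\begin{equation}\label{eq:C0}
-C_0\le\varphi_t\le n\log(1+A).
\end{equation}

On each chart of a fixed finite cover,
$\omega_t\le\ddb(\varphi_t+C|z|^2)$, with $C$ independent of $t$. These
plurisubharmonic potentials are uniformly bounded by \eqref{eq:C0}. The
Chern--Levine--Nirenberg inequality bounds the mass of
$(\ddb\phi)^{n-1}$ on a compact subset of a chart by a constant times
$\|\phi\|_\infty^{n-1}$, for any bounded plurisubharmonic $\phi$.
Consequently,
\begin{equation}\label{eq:mass}
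\int_M\omega_t^{n-1}\wedge\omega_g\le C_2,
\end{equation}
with $C_2$ independent of $t$.

Let $M_t$ be the set where $\Theta_{h_t}$ is nondegenerate with at most one
negative eigenvalue. We claim that
\begin{equation}\label{eq:morse}
\mathbf 1_{M_t}\,\Theta_{h_t}^n
\ge\omega_t^n-nt\,\omega_t^{n-1}\wedge\omega_g.
\end{equation}
Let $b_1\ge\dots\ge b_n>0$ be the eigenvalues of $t\omega_g$ with respect
to $\omega_t$. After division by $\omega_t^n$, the claim reads
$\mathbf 1_{M_t}\prod_j(1-b_j)\ge1-\sum_jb_j$. Outside $M_t$, we have
$b_1\ge1$, so the right side is nonpositive. If $b_1<1$, the inequality
follows by induction on $n$. In the remaining case only $b_1$ exceeds $1$,
and the product is at least $1-b_1$. This proves \eqref{eq:morse}.

By \eqref{eq:C0}--\eqref{eq:morse},
\[
\int_{M_t}\Theta_{h_t}^n\ge e^{-C_0}\int_M\omega_g^n-ntC_2>0
\]
for small $t$. By Proposition~\ref{prop:bundles}(c), $K_M$ is big and $M$
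is Moishezon. Since $M$ contains no rational curve, parts (d) and (e) of
that proposition show that $M$ is projective and $K_M$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
The metric $g_0$ exists by Lemma~\ref{lem:ample} and
Proposition~\ref{prop:bundles}(f). Theorem~\ref{thm:KE} gives
\eqref{eq:compare}, the equivalence of (ii) and (iii), and the implication
(i) $\Rightarrow$ (ii). If (ii) holds, then $s=\hat s=-n(n+1)$. So $H_g$
has mean value $-2$ at every point. Since $H_g\le-2$, this gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The metric $-\frac c2g$ has $H\equiv-2$. By Theorem~\ref{thm:compare}, it
equals $g_0$ and is therefore K\"ahler. The description of the universal
cover follows from the classification of K\"ahler space forms \cite{KN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rbc}]
Taking $a=(1,0,\dots,0)$ and $a=(1,\dots,1)$ in \eqref{eq:rbc}, we get
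$H_g\equiv c$ and $s=nc$. Since $s+\hat s=n(n+1)c$, it follows that
$\hat s=n^2c$. By Lemma~\ref{lem:div},
\[
n(1-n)c\int_M\dd V_g=\int_M|\eta|_g^2\,\dd V_g.
\]
Hence $c\le0$, as in \cite{YZ}. If $c<0$, then $g$ is K\"ahler by
Theorem~\ref{thm:main}. The right side then vanishes, while the left side
is positive. So $c=0$.
\end{proof}

\section{Examples of non-K\"ahler Hermitian metrics}
Two standard examples show that Theorem~\ref{thm:main} needs both the
constancy of $H_g$ and the condition $c\ne0$.

\begin{example}
Let $(M,g_0)$ be a compact ball quotient of dimension $n\ge2$ with
$H_{g_0}\equiv-2$. For a nonconstant smooth real function $\phi$, put
$g=e^{\varepsilon\phi}g_0$. Then
\[
H_g(v)=e^{-\varepsilon\phi}
\Bigl(-2-\varepsilon\,
\frac{\phi_{j\bar k}v^j\bar v^k}{|v|_{g_0}^2}\Bigr),
\qquad
\dd\omega_g=\varepsilon\,\dd\phi\wedge\omega_g.
\]
So $g$ is not K\"ahler for $\varepsilon\ne0$, although $H_g\to-2$ uniformly
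as $\varepsilon\to0$. Thus no pinching condition can replace constancy.
\end{example}

\begin{example}
The Iwasawa threefold is the quotient of the complex Heisenberg group by
its lattice of Gaussian integer points. It has a global holomorphic coframe
\[
\theta^1=\dd z^1,\qquad\theta^2=\dd z^2,\qquad
\theta^3=\dd z^3-z^1\dd z^2.
\]
The metric $\sum_j|\theta^j|^2$ has a holomorphic unitary frame, so its
Chern curvature vanishes and $H\equiv0$. The holomorphic form $\theta^3$ is
not closed. Hence this compact manifold admits no K\"ahler metric.
\end{example}

\begin{thebibliography}{99}
\bibitem{AP} M. Abate and G. Patrizio, \emph{Finsler Metrics---A Global
Approach}, Lecture Notes in Math. 1591, Springer, 1994.

\bibitem{ADM} V. Apostolov, J. Davidov and O. Mu\v skarov, Compact
self-dual Hermitian surfaces, \emph{Trans. Amer. Math. Soc.} 348 (1996).

\bibitem{Au} T. Aubin, \'Equations du type Monge--Amp\`ere sur les
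vari\'et\'es k\"ahl\'eriennes compactes, \emph{Bull. Sci. Math.} 102
(1978).

\bibitem{Ba} A. Balas, Compact Hermitian manifolds of constant holomorphic
sectional curvature, \emph{Math. Z.} 189 (1985).

\bibitem{BG} A. Balas and P. Gauduchon, Any Hermitian metric of constant
non-positive (Hermitian) holomorphic sectional curvature on a compact
complex surface is K\"ahler, \emph{Math. Z.} 190 (1985).

\bibitem{Ca} P. Cascini, Rational curves on complex manifolds,
\emph{Milan J. Math.} 81 (2013).

\bibitem{CCN} H. Chen, L. Chen and X. Nie, Chern--Ricci curvatures,
holomorphic sectional curvature and Hermitian metrics, \emph{Sci. China
Math.} 64 (2021).

\bibitem{Ch} P. Cherrier, \'Equations de Monge--Amp\`ere sur les
vari\'et\'es hermitiennes compactes, \emph{Bull. Sci. Math.} 111 (1987).

\bibitem{De85} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de
Morse pour la $d''$-cohomologie, \emph{Ann. Inst. Fourier} 35 (1985).

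\bibitem{De92} J.-P. Demailly, Regularization of closed positive currents
and intersection theory, \emph{J. Algebraic Geom.} 1 (1992).

\bibitem{DT} S. Diverio and S. Trapani, Quasi-negative holomorphic
sectional curvature and positivity of the canonical bundle,
\emph{J. Differential Geom.} 111 (2019).

\bibitem{Fo} F. Forstneri\v c, Manifolds of holomorphic mappings from
strongly pseudoconvex domains, \emph{Asian J. Math.} 11 (2007).

\bibitem{KN} S. Kobayashi and K. Nomizu, \emph{Foundations of Differential
Geometry}, Vol.~II, Interscience, 1969.

\bibitem{LS} M.-C. Lee and J. Streets, Complex manifolds with negative
curvature operator, \emph{Int. Math. Res. Not.} (2021).

\bibitem{LLQ} J. Li, L. Li and C. Qiu, Rigidity of K\"ahler--Finsler
metrics with constant radial curvature, arXiv:2610.39989.

\bibitem{OAI} OpenAI, Canonical ampleness of compact hyperbolic K\"ahler
manifolds, preprint, September 2026, \texttt{github.com/openai/math}.

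\bibitem{PS} A. Pressley and G. Segal, \emph{Loop Groups}, Oxford
University Press, 1986.

\bibitem{RZ} P. Rao and F. Zheng, Pluriclosed manifolds with constant
holomorphic sectional curvature, \emph{Acta Math. Sin. (Engl. Ser.)} 38
(2022).

\bibitem{Ro} J.-P. Rosay, Poletsky theory of disks on holomorphic
manifolds, \emph{Indiana Univ. Math. J.} 52 (2003).

\bibitem{SY} Y.-T. Siu and S.-T. Yau, Compact K\"ahler manifolds of
positive bisectional curvature, \emph{Invent. Math.} 59 (1980).

\bibitem{Ta} K. Tang, Holomorphic sectional curvature and K\"ahler-like
metric (in Chinese), \emph{Sci. Sin. Math.} 51 (2021).

\bibitem{TY} V. Tosatti and X. Yang, An extension of a theorem of Wu--Yau,
\emph{J. Differential Geom.} 107 (2017).

\bibitem{VP} D. Villalobos-Paz, Moishezon spaces and projectivity
criteria, arXiv:2105.14630.

\bibitem{WY} D. Wu and S.-T. Yau, Negative holomorphic curvature and
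positive canonical bundle, \emph{Invent. Math.} 204 (2016).

\bibitem{YZ} X. Yang and F. Zheng, On real bisectional curvature for
Hermitian manifolds, \emph{Trans. Amer. Math. Soc.} 371 (2019).

\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge--Amp\`ere equation, I, \emph{Comm. Pure
Appl. Math.} 31 (1978).
\end{thebibliography}

\end{document}
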